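\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage{amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\supp}{\operatorname{supp}}

\title{Sharper counts of solutions to invariant equations in dense sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that a subset of $\{1,\dots,N\}$ of density $\alpha$ contains at least $\exp(-C\log^{2+2/(k-2)+\epsilon}(2/\alpha))N^{k-1}$ solutions to any fixed invariant equation in $k\geq 3$ variables. For convex equations the exponent cannot be smaller than $2$. Consequently, a set without solutions in distinct variables has size at most $C\exp(-\log^{1/2-1/(2k-2)-\epsilon}N)N$. The main tool is a hypercontractive inequality for convolution with a set that has no density increment.
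\end{abstract}
\maketitle

\section{Introduction}
An equation
\begin{equation}\label{eq:main}
a_1x_1+a_2x_2+\cdots+a_kx_k=0
\end{equation}
with non-zero integer coefficients is \emph{invariant} if the coefficients add up to zero. Behrend~\cite{behrend} found sets of size $\exp(-C\log^{1/2}N)N$ in $\{1,\dots,N\}$ with only constant solutions to $x+y=2z$. His construction also works for $x_1+\cdots+x_{k-1}=(k-1)x_k$.

Upper bounds of the shape $\exp(-c\log^{\gamma}N)N$ were obtained by Schoen and Shkredov~\cite{many} for $k\geq6$, and by Schoen and Sisask~\cite{schoen} for $k=4$, with $\gamma=1/7$. Kelley and Meka~\cite{kelley} reached this shape for three-term progressions. Their exponent was raised to $1/9$ by Bloom and Sisask~\cite{bs2} and to $1/6-o(1)$ by Raghavan~\cite{rag}. For long equations Ko\'sciuszko~\cite{kos} obtained exponents tending to $1/6$, and a preprint of Ko\'sciuszko and Schoen~\cite{ks} states the exponent $1/5$ for $k\geq8$.

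We study the stronger, counting form of the problem. Improving on Bloom~\cite{bloom}, Ko\'sciuszko~\cite{kos} proved that for $k\geq4$ a set of density $\alpha$ contains at least
\[\exp(-C\log^{7}(2/\alpha))N^{k-1}\]
solutions to \eqref{eq:main}. He also showed that $7$ cannot in general be replaced by anything below $2$. We replace it by any number larger than
\[\beta_k=2+\frac{2}{k-2}.\]

\begin{theorem}\label{thm:count}
Fix an invariant equation in $k\geq3$ variables and $\epsilon>0$. There is a constant $C$ such that every $A\subseteq\{1,\dots,N\}$ of size $\alpha N>0$ contains at least
\[\exp(-C\log^{\beta_k+\epsilon}(2/\alpha))N^{k-1}\]
solutions. The same holds for $A\subseteq\mathbb{Z}/N\mathbb{Z}$ when $N$ is a prime dividing none of the coefficients.
\end{theorem}

\begin{theorem}\label{thm:free}
Fix an invariant equation in $k\geq3$ variables and $\epsilon>0$. If $A\subseteq\{1,\dots,N\}$ contains no solution in distinct variables, then
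\[|A|\leq C\exp\bigl(-\log^{\frac12-\frac1{2k-2}-\epsilon}N\bigr)N.\]
\end{theorem}

For $k=5,6,7$ the exponents in Theorem~\ref{thm:count} are, up to $\epsilon$, equal to $8/3$, $5/2$, $12/5$, and those in Theorem~\ref{thm:free} are $3/8$, $2/5$, $5/12$. In the last section we apply Theorem~\ref{thm:count} to Sidon sets.

One would like to have the exponent $2$ in Theorem~\ref{thm:count} for every fixed $k$, and we do not prove this. Our Bohr sets have rank about $\log^{k/(k-2)}(2/\alpha)$. For even $k$, Hosseini, Kelley and Lovett~\cite[Theorem 4]{hkl} showed that in $\mathbb F_2^n$ this codimension is necessary for almost-periodicity of $k/2$-fold convolutions in total variation.

The proof rests on Theorem~\ref{thm:hyper}. Roughly, it says that if increasing the density of $A$ by a factor $e^s$ costs more than $Ks$ new frequencies, then convolving with $A$ divides the logarithm of the $L_2$ norm by almost $K$. Each variable of the equation contributes one such factor.

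Several ingredients come from earlier work. The general scheme of almost-periodicity followed by Chang's lemma is that of Croot and Sisask~\cite{cs} and Sanders~\cite{sanders}. Lemma~\ref{lem:entropy} was inspired by an inequality of Polcyn, Reiher and Schoen~\cite{prs}, which controls almost-periods by second differences of entropy in groups of bounded torsion. Its proof resamples a tuple inside its orbit, as Fei~\cite{fei} does. Shifting different samples by different multiples, and applying Chang's lemma to the square root of a density, both appear in~\cite{hkl}. Proposition~\ref{prop:core} is related to the entropic Freiman theorems of~\cite{ggmt,rag2}. Sifting and unbalancing are due to Kelley and Meka~\cite{kelley}, and we localize them following~\cite{bs}. Charging the rank to the size of the increment is an idea used in~\cite{rag}.

\section{Notation}
We work in $G=\mathbb{Z}/p\mathbb{Z}$ with $p$ prime. Convolutions, Fourier transforms and the norms $\|\cdot\|_q$ use the counting measure. We write $\mu_S=1_S/|S|$, $\tilde f(x)=f(-x)$, $f(S)=\sum_{x\in S}f(x)$ and $\E_Sf=f(S)/|S|$. For a set $B$ we put
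\[\|f\|_B=|B|^{1/2}\|f\|_2,\]
so that $\|\mu_B\|_B=1$. Shannon entropy and mutual information are denoted by $H$ and $I$.

The Bohr set with frequency set $\Gamma\subseteq\widehat G$, rank $d=|\Gamma|$ and radius $\rho\leq2$ is
\[B=\mathrm{Bohr}(\Gamma,\rho)=\{x:|1-\gamma(x)|\leq\rho\text{ for all }\gamma\in\Gamma\}.\]
We put $B_\delta=\mathrm{Bohr}(\Gamma,\delta\rho)$, and call $B$ \emph{regular} if $\bigl||B_{1+\delta}|/|B|-1\bigr|\leq12d|\delta|$ whenever $|\delta|\leq1/12d$. It is standard that $|B|\geq(\rho/2\pi)^dp$ and that $B_\delta$ is regular for some $\delta\in[1/2,1]$, see~\cite{schoen,taovu}. For $a\neq0$ the set $a\cdot B=\{ax:x\in B\}$ is a Bohr set with the same rank and radius, and it is regular if $B$ is.

Throughout, $L$ is a large parameter, which in the end will be about $\log(2/\alpha)$, and
\[\lambda=\exp(-\log^2L).\]
The symbol $o(1)$ refers to $L\to\infty$. Implied constants may depend on the equation, on parameters described as fixed, and on the implied constants in the hypotheses. They never depend on $L$ or $p$. In Sections 3--5 we use the following conventions for regular Bohr sets $B$ and $U$ of rank $L^{O(1)}$.
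\begin{itemize}
\item $B^+$ stands for $B_{1+t\lambda}$ with some $0\leq t\leq L^{O(1)}$, which may grow from line to line. By regularity, $|B^+|=(1+o(1))|B|\leq2|B|$.
\item $U\prec_mB$ means that the frequency set of $U$ is that of $B$ with at most $m$ characters added, and that the radius of $U$ is between $\exp(-O(\log^3L))$ and $\lambda$ times that of $B$. We omit $m$ when it does not matter.
\end{itemize}
If $U\prec B$, then $U\subseteq B_\lambda$, so adding $L^{O(1)}$ copies of $U$ to $B^+$ keeps us inside $B^+$. A set $U\prec_0B$ always exists.

\section{Tools for finding almost-periods}
We use Sanders's local form of Chang's lemma, as stated in~\cite[Proposition 5.3]{schoen}.

\begin{proposition}[Chang--Sanders]\label{prop:chang}
Let $\delta,\zeta\in(0,1]$, let $U=\mathrm{Bohr}(\Gamma,\rho)$ be regular of rank $d$, and let $W\subseteq U$ have density $\omega>0$. There are $\Lambda\subseteq\widehat G$ with $|\Lambda|\ll\delta^{-2}\log(2/\omega)$ and $\rho'\gg\rho\zeta\delta^2/(d^2\log(2/\omega))$ such that $|1-\gamma(u)|\leq\zeta$ whenever $|\widehat{\mu_W}(\gamma)|\geq\delta$ and $u\in\mathrm{Bohr}(\Gamma\cup\Lambda,\rho')$.
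\end{proposition}

In our applications $\rho'\geq L^{-O(1)}\rho$, so the conclusion holds on some $U'\prec_{|\Lambda|}U$.

The next lemma is the heart of the argument. It says that if adding copies of $T$ to $X$ increases the entropy at a nearly constant rate, then conditioning on only $O(J)$ copies of $T$ produces a variable that increases it about $2^{J}$ times less.

\begin{lemma}\label{lem:entropy}
Let $J\geq2$ be even and $n=3J+1$. Let the list $c_1,\dots,c_n$ contain $(-2)^j$ three times for each $0\leq j<J$, and $2^J$ once. Let $X,T_0,T_1,\dots,T_n$ be independent $G$-valued random variables, with $T_1,\dots,T_n$ identically distributed. Put
\[h_j=H(X+T_1+\cdots+T_j),\qquad\Delta_j=h_j-h_{j-1},\qquad\Omega=(T_i-c_iT_0)_{1\leq i\leq n}.\]
Then $\Delta_1\geq\cdots\geq\Delta_n\geq0$ and
\[H(X+T_0\mid\Omega)-H(X)\leq n(\Delta_1-\Delta_n)+2^{-J}\Delta_n.\]
\end{lemma}
\begin{proof}
We have $\Delta_j=I(X+T_1+\cdots+T_j;T_1)$, so the first claim follows from data processing, for any number of summands.

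Given $\Omega$, draw $T_0'$ from the conditional distribution of $T_0$, independently of everything else, and put $T_i'=\Omega_i+c_iT_0'$. The tuple $T'=(T_1',\dots,T_n')$ has the same distribution as $(T_1,\dots,T_n)$, so its entries are independent. Let $V=X+T_1+\cdots+T_n$. Since $\sum c_i=1$, we have $V=X+T_0+\sum\Omega_i$, and therefore
\begin{equation}\label{eq:upper}
I(V;T')\leq I(V;\Omega,T_0')=I(V;\Omega)=h_n-H(X+T_0\mid\Omega).
\end{equation}

For $0\leq j<J$, say that a triple $R$ of indices has type $j$ if its multipliers are $(-2)^j,(-2)^j,(-2)^{j+1}$. These add up to zero, so $\sum_{i\in R}T_i'=\sum_{i\in R}T_i$. Writing $T_R'=(T_i')_{i\in R}$, we get
\[I(V;T_R')\geq I\Bigl(V;\sum_{i\in R}T_i\Bigr)=h_n-h_{n-3}\geq3\Delta_n.\]

Spread the weight $w_j=1+\frac12(-\frac12)^j$ evenly over the triples of type $j$. We have $2w_0=3$, $2w_j+w_{j-1}=3$ and $w_{J-1}=1-2^{-J}$. Hence each index is covered with total weight $1$, except for the one with multiplier $2^J$, which is covered with weight $1-2^{-J}$. Add this index as a singleton of weight $2^{-J}$.

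For the resulting weights $w_R$, Shearer's inequality gives $H(T'\mid V)\leq\sum w_RH(T_R'\mid V)$, while independence gives $H(T')=\sum w_RH(T_R')$. Thus
\[I(V;T')\geq\sum_Rw_RI(V;T_R')\geq(n-2^{-J})\Delta_n.\]
Combining this with \eqref{eq:upper} and $h_n-H(X)\leq n\Delta_1$ proves the lemma.
\end{proof}

Iterating the lemma turns slow growth of entropy into a Bohr set.

\begin{proposition}\label{prop:core}
There is an absolute constant $C_0\geq1$ with the following property. Let $U\prec B$, $1\leq\Delta\leq L$ and $1\leq R\leq L^{O(1)}$. Let $X$ and $T$ be independent, with values in $B^+$ and $U$ respectively, and suppose that
\[\max_x\mathbb P(X=x)\leq e^{L^2}/|B|,\qquad H(T)\geq\log|U|-R,\qquad H(X+T)\leq H(X)+\Delta.\]
Then there is $U'\prec_mU$ with $m\leq RL^{o(1)}$ such that $H(X+Y)\leq H(X)+C_0\Delta$, where $Y$ is uniform on $U'$ and independent of $X$.
\end{proposition}
\begin{proof}
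Let $Q_0$ be a large absolute constant and $Q_{i+1}=Q_i^{5/4}$. Starting from $(X,T,U,R)$, we construct regular Bohr sets $U^i$, numbers $R_i$, and independent variables $X^i\in B^+$ and $T^i\in U^i$ such that
\[H(X^i+T^i)-H(X^i)\leq\delta_i:=\Delta Q_0/Q_i,\qquad H(T^i)\geq\log|U^i|-R_i.\]
We stop as soon as $Q_i\geq Q_0L^6$, which takes $O(\log\log L)$ steps.

In step $i$, let $J$ be the least even integer with $2^J\geq Q_i$, and put $n=3J+1$ and $b=\lceil Q_i^{1/2}\rceil$. As $Q_0$ is large, $3(n+1)\leq Q_i^{1/4}$. Add independent copies of $T^i$ to $X^i$ one at a time. The increments of entropy are non-increasing and lie in $[0,\delta_i]$. So in one of the first $b$ blocks of $n$ consecutive increments, the first and the last differ by at most $\delta_i/b$. Let $X^{i+1}$ be the sum formed just before that block. Then
\begin{equation}\label{eq:enlarge}
H(X^{i+1})-H(X^i)\leq nb\delta_i\leq\Delta Q_0Q_i^{-1/4}.
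\end{equation}

Let $U^{i+1}$ be a regular set $U^i_\delta$ with $\delta\in[\lambda/2,\lambda]$. Apply Lemma~\ref{lem:entropy} to $X^{i+1}$ and copies of $T^i$, with $T_0$ uniform on $U^{i+1}$. It gives
\[H(X^{i+1}+T_0\mid\Omega)-H(X^{i+1})\leq(n+1)Q_i^{-1/2}\delta_i\leq\delta_{i+1}/3.\]
Since $2^J\leq L^{O(1)}$, each coordinate of $\Omega$ lies in $(U^i)^+$. Hence
\[H(T_0\mid\Omega)=H(T_0)+nH(T^i)-H(\Omega)\geq\log|U^{i+1}|-n(R_i+1).\]
For each value of $\Omega$, both the growth of entropy and the deficit from $\log|U^{i+1}|$ are non-negative. By Markov's inequality we can take $T^{i+1}$ to be $T_0$ conditioned on a suitable value of $\Omega$, with $R_{i+1}=3n(R_i+1)$.

Let $X^*,T^*,U^*,R_*$ be the final objects and $\delta=L^{-5}$. We always had $n=O(\log L)$, so $R_*\leq RL^{o(1)}$. Also $U^*\prec_0U$ and $H(X^*+T^*)-H(X^*)\leq\delta$. By \eqref{eq:enlarge}, $H(X^*)\leq H(X)+O(\Delta)$ with an absolute implied constant.

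Let $\phi^2$ and $\psi^2$ be the distributions of $X^*$ and $X^*+T^*$, where $\phi,\psi\geq0$. The difference $H(X^*+T^*)-H(X^*)$ is the average over $t\sim T^*$ of the relative entropy of $X^*+t$ with respect to $X^*+T^*$. That relative entropy is at least $\|\phi(\cdot-t)-\psi\|_2^2$. Therefore $T^*$ lies in
\[W=\{t\in U^*:\|\phi(\cdot-t)-\psi\|_2^2\leq2\delta\}\]
with probability at least $1/2$. It follows that $H(T^*)\leq\log2+\frac12\log|W|+\frac12\log|U^*|$, so $\log(|U^*|/|W|)\leq2R_*+2$.

Averaging $\|\phi(\cdot-t)-\phi(\cdot-t')\|_2^2\leq8\delta$ over $t,t'\in W$ gives
\[\E_\gamma|\widehat\phi(\gamma)|^2\bigl(1-|\widehat{\mu_W}(\gamma)|^2\bigr)\leq4\delta.\]
So the characters with $|\widehat{\mu_W}(\gamma)|<1/2$ contribute at most $6\delta$ to $\E_\gamma|\widehat\phi(\gamma)|^2=1$. Proposition~\ref{prop:chang} provides $U'\prec_{O(R_*)}U^*$ on which all the other characters are within $L^{-3}$ of $1$. Hence $\|\phi(\cdot-u)-\phi\|_2^2\leq25\delta$ for $u\in U'$. The total variation distance $v$ between $X^*$ and $X^*+Y$ is therefore at most $5L^{-5/2}$.

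Write these two distributions as $(1-v)P+vP_1$ and $(1-v)P+vP_2$, with probability measures $P,P_1,P_2$. If $v>0$, then $P_1\leq e^{L^2}/(v|B|)$ and $P_2$ is supported on $B^+$. So
\[H(X^*+Y)-H(X^*)\leq\log2+v\bigl(H(P_2)-H(P_1)\bigr)\leq\log2+v\bigl(L^2+\log(2/v)\bigr)\leq2.\]
Finally $H(X+Y)\leq H(X^*+Y)$, because $X^*$ is $X$ plus an independent variable.
\end{proof}

To create variables of slow growth we need two elementary lemmas.

\begin{lemma}\label{lem:level}
Let $g:G\to[0,1]$, let $\nu$ be a probability measure, and suppose that $\E_S\,g*\nu\geq\tau>\tau'>0$. Then $|\{g\geq\tau'\}|\geq(\tau-\tau')|S|$.
\end{lemma}
\begin{proof}
Sum the inequality $g*\nu\leq\tau'+1_{\{g\geq\tau'\}}*\nu$ over $S$.
\end{proof}

The second lemma is a form of sifting. It places a sumset almost entirely inside a level set of a convolution.

\begin{lemma}\label{lem:sift}
Let $P,U\subseteq G$ be non-empty, let $g:G\to[0,1]$, and let $\mu$ be a probability measure with $\|\mu\|_\infty|\supp\mu-U|\leq e^R$. Put $h=g*\mu$. Let $M$ be a positive integer, $\theta>0$ and $0<\Sigma\leq\sum_{x\in P}h(x)^M$. Then there are probability measures $f$ on $P-U$ and $\nu$ on $U$ such that
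\[f\leq\frac4\Sigma,\qquad\nu\leq\frac{4e^{RM}|P-U|}{\Sigma}\mu_U,\qquad(f*\nu)(\{h<\theta\})\leq\frac{2\theta^M|P-U|}{\Sigma}.\]
\end{lemma}
\begin{proof}
For $\omega\in G^M$ put
\[f_\omega(y)=1_{P-U}(y)\prod_ig(y-\omega_i),\qquad\nu_\omega(u)=\mu_U(u)\prod_i\mu(\omega_i+u),\]
and let $a_\omega$ and $b_\omega$ be their total masses. Then $\sum b_\omega=1$ and
\begin{equation}\label{eq:sift}
\sum_\omega f_\omega(y)\nu_\omega(u)=1_{P-U}(y)\mu_U(u)h(y+u)^M.
\end{equation}
In particular $Z:=\sum a_\omega b_\omega\geq\Sigma$.

At most $D=|\supp\mu-U|^M$ of the $b_\omega$ are non-zero. Discard all $\omega$ with $a_\omega<Z/4$ or $b_\omega<Z/(4D|P-U|)$. Since $a_\omega\leq|P-U|$, the remaining $\omega$ contribute at least $Z/2$ to $Z$. For each of them, $f=f_\omega/a_\omega$ and $\nu=\nu_\omega/b_\omega$ satisfy the first two bounds. By \eqref{eq:sift} we have $\sum_\omega(f_\omega*\nu_\omega)(\{h<\theta\})\leq\theta^M|P-U|$, so one of them satisfies the third.
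\end{proof}

We can now replace a dense measure by a Bohr set. The important point is that the rank is essentially $R$, even though the level $\tau$ may be exponentially small.

\begin{theorem}\label{thm:periods}
Fix $q\geq1$ and $\sigma_0>0$. Let $U\prec B$, $\sigma_0\leq\sigma\leq L$ and $\max(1,\sigma)\leq R\leq L^{O(1)}$. Let $g:G\to[0,1]$ be supported on $B^+$, and let $\nu\leq e^R\mu_U$ be a probability measure. Suppose that $\tau\geq e^{-q\sigma}$ and that $S=\{g*\nu\geq\tau\}$ has at least $e^{-q\sigma}|B|$ elements. Then there is $U'\prec_mU$ with $m\leq RL^{o(1)}$ such that
\[|\{g*\mu_{U'}\geq\tau e^{-\sigma/8}\}|\geq e^{-O(\sigma)}|B|.\]
\end{theorem}
\begin{proof}
By Lemma~\ref{lem:level} it is enough to find $U'$, a probability measure $\nu'$, and a set $V$ of size at least $e^{-O(\sigma)}|B|$ such that
\begin{equation}\label{eq:goal}
\E_V\,g*\mu_{U'}*\nu'\geq\tau e^{-\sigma/16}.
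\end{equation}
Let $\sigma_1$ be a large constant depending on $q$.

Suppose first that $\sigma\leq\sigma_1$. The measure $\nu$ is a convex combination of measures $\mu_W$ with $W\subseteq U$ and $|W|=\max(1,\lfloor e^{-R}|U|\rfloor)$. One of them has $\E_S\,g*\mu_W\geq\tau$. Apply Proposition~\ref{prop:chang} with $\zeta=\delta$ a small constant. By Parseval's identity we obtain $U'\prec_{O(R)}U$ with
\[\|g*\mu_W*\mu_{U'}-g*\mu_W\|_2\leq2\delta\|g\|_2\leq2\delta(2|B|)^{1/2}.\]
The Cauchy--Schwarz inequality gives \eqref{eq:goal} with $V=S$ and $\nu'=\mu_W$.

Now let $\sigma>\sigma_1$. Put $c=1/(224C_0)$ and choose $U^2\prec_0U^1\prec_0U$. Apply Lemma~\ref{lem:sift} to $g*\nu$ and $U^1$, with
\[P=S,\qquad M=\lceil(q+1)/c\rceil,\qquad\Sigma=\tau^Me^{-q\sigma}|B|,\qquad\theta=\tau e^{-c\sigma}.\]
We get $f_1\leq e^{O(\sigma)}/|B|$ and $\nu_1\leq e^{O(R)}\mu_{U^1}$ such that $f_1*\nu_1$ gives mass at least $1-4e^{-\sigma}\geq3/4$ to $S_1=\{g*\nu\geq\tau e^{-c\sigma}\}$. Let $h=1_{S_1}*\tilde\nu_1$. Then $f_1(\{h\geq1/2\})\geq1/2$, so
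\[|\{h\geq1/2\}|\geq2e^{-C\sigma}|B|\]
for some $C\geq1$ depending only on $q$.

Let $b=\lceil1+2C/c\rceil$ and $V_j=\{h\geq\exp(-c\sigma b^{-j})\}$ for $0\leq j\leq b$. As $\sigma_1$ is large, all these sets contain $\{h\geq1/2\}$, and they lie in $B^+$. Hence $|V_{j-1}|\leq e^{c\sigma}|V_j|$ for some $j\geq1$. Put $V=V_{j-1}$. Apply Lemma~\ref{lem:sift} to $h$ and $U^2$, with
\[P=V_j,\qquad M=b^j,\qquad\Sigma=e^{-c\sigma}|V_j|,\qquad\theta=\exp(-c\sigma b^{1-j}).\]
Here $\theta^M\leq e^{-c\sigma-2C\sigma}$. We obtain independent variables $X\in B^+$ and $T\in U^2$ with
\[\max_x\mathbb P(X=x)\leq\frac{4e^{2c\sigma}}{|V|},\quad H(T)\geq\log|U^2|-O(R),\quad\mathbb P(X+T\notin V)\leq2e^{-C\sigma}.\]
Since $|B^+|\leq e^{C\sigma}|V|$, it follows that
\[H(X+T)\leq\log|V|+\log2+2C\sigma e^{-C\sigma}\leq H(X)+3c\sigma.\]
Proposition~\ref{prop:core} gives $U'$ of the required rank with $H(X+Y)-H(X)\leq3C_0c\sigma$, where $Y$ is uniform on $U'$.

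Choose $t$ with $\mathbb P(X+t\in V)\geq1/2$, and let $X'$ be $X+t$ conditioned on this event. Revealing whether the event holds lowers $H(X)$ by at most $\log2$ and does not raise $H(X+Y)$. On the complementary event, adding $Y$ does not lower the entropy. Therefore
\[H(X'+Y)\leq H(X')+2(3C_0c\sigma+\log2)\leq\log|V|+7C_0c\sigma.\]
The distribution of $X'$ is at most $8e^{2c\sigma}\mu_V$, and every probability measure $P$ satisfies $\|P\|_2^2\geq e^{-H(P)}$. So
\[\E_V\,1_V*\mu_{U'}*\mu_{U'}=|V|\,\|\mu_V*\mu_{U'}\|_2^2\geq e^{-12C_0c\sigma}.\]
Finally, $g*\nu*\tilde\nu_1\geq\tau e^{-c\sigma}h\geq\tau e^{-2c\sigma}1_V$. As $14C_0c=1/16$, we get \eqref{eq:goal} with $\nu'=\nu*\tilde\nu_1*\mu_{U'}$.
\end{proof}

\section{Sets without a density increment}
Let $B$ be a regular Bohr set of rank $d$ and radius $\rho$. We say that $A\subseteq B$ is \emph{$(K,\eta)$-spread} in $B$ if $\alpha=|A|/|B|\geq e^{-L}$ and
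\[\|1_A*\mu_U\|_\infty\leq\alpha e^{\eta+m/K}\]
for all $m\geq0$ and all regular Bohr sets $U$ of rank at most $d+m$ and radius at least $\rho\exp(-\log^4L)$. The aim of this section is the following inequality.

\begin{theorem}\label{thm:hyper}
Fix $\epsilon,\xi\in(0,1)$. There is $\eta>0$ such that the following holds for large $L$. Let $L^{2\epsilon}\leq K\leq L^{O(1)}$, let $A$ be $(K,\eta)$-spread in $B$, and let $E\prec_0B$. Then every probability measure $f$ on $E^+$ satisfies
\[\|\mu_A*f\|_B\leq(1+\xi)\|f\|_E^{\theta},\qquad\text{where }\theta=L^\epsilon/K.\]
\end{theorem}

Let $w\geq0$ be supported on $B^+$, with $\sum_xw(x)=|B|$. A \emph{$(\kappa,q,\sigma_0)$-witness} for $w$ is a pair $(f,\sigma)$, where $\sigma\geq\sigma_0$ and $f$ is a probability measure on $E^+$, such that
\[f\leq e^{\kappa\sigma}/|E|\qquad\text{and}\qquad|\{w*f\geq e^\sigma\}|\geq e^{-q\sigma}|B|.\]
Note that this forces $\sigma\leq\log\|w\|_\infty$. We show that witnesses survive smoothing by a Bohr set whose additional rank is proportional to $\log\|w\|_\infty$.

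\begin{lemma}\label{lem:smooth}
Fix $q\geq2$ and $\sigma_0>0$, and let $1\leq\kappa\leq L^{O(1)}$. Suppose that $\ell=\log\|w\|_\infty\leq L$ and that $w$ has a $(\kappa,q,\sigma_0)$-witness. Then there is $U\prec_mE$ with $m\leq\kappa\ell L^{o(1)}$ such that $w*\mu_U$ has an $(O(\kappa),O(1),\sigma_0/8)$-witness.
\end{lemma}
\begin{proof}
The constants $C_1,C_2,C_3$ below depend only on $q$ and $\sigma_0$. Choose $U^0\prec_0E$. Let $(f,\sigma)$ be a witness, and put $S=\{w*f\geq e^\sigma\}$, $s=|S|/|B|$ and $h=1_S*\tilde w/|B|$. For every probability measure $f'$ we have
\[\sum_xf'(x)h(x)=s\,\E_S\,w*f'.\]
By Jensen's inequality, for every positive integer $M$,
\[\sum_{x\in\supp f}h(x)^M\geq\Sigma:=|E|e^{-\kappa\sigma}(se^\sigma)^M.\]

Apply Lemma~\ref{lem:sift} to $h$ and $U^0$ with $P=\supp f$, $e^R=2e^\ell$, threshold $se^{3\sigma/4}$ and $M=\lceil C_1\kappa\rceil$. If $C_1$ is large, the exceptional mass is at most $4e^{\kappa\sigma-M\sigma/4}\leq1-e^{-\sigma_0/4}$. Using $s\geq e^{-q\sigma}$ and $\sigma_0\leq\sigma\leq\ell$, we obtain probability measures $f'$ on $\supp f+U^0$ and $\nu$ with
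\begin{equation}\label{eq:split}
f'\leq e^{C_2\kappa\sigma}/|E|,\qquad\nu\leq e^{O(\kappa\ell)}\mu_{U^0},\qquad\E_S\,w*f'*\nu\geq e^{\sigma/2}.
\end{equation}

Let $C_3\geq\max(2,C_2)$ be large. Suppose that $|\{w*f'\geq e^{\sigma'}\}|\geq e^{-q\sigma'}|B|$ for some $\sigma'\geq C_3\sigma$. Then $(f',\sigma')$ is another $(\kappa,q,\sigma_0)$-witness, and we start again with it. Since $\sigma$ at least doubles, this happens $O(\log L)$ times, and the supports stay in $E^+$.

We may therefore assume that there is no such $\sigma'$. Then
\[\sum_x\bigl(w*f'(x)-e^{C_3\sigma}\bigr)_+\leq|B|\int_{C_3\sigma}^\infty e^{(1-q)u}\,du\leq e^{(q-C_3)\sigma}|S|\leq(e^{\sigma/2}-e^{\sigma/3})|S|.\]
Put $g=\min(1,e^{-C_3\sigma}w*f')$. By \eqref{eq:split} we have $\E_S\,g*\nu\geq e^{(1/3-C_3)\sigma}$. As $g*\nu\leq1$, it follows that $g*\nu\geq e^{(1/4-C_3)\sigma}$ on a set of size at least $e^{-O(\sigma)}|B|$.

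Theorem~\ref{thm:periods}, with $R=O(\kappa\ell)$, now gives $U$ such that $g*\mu_U\geq e^{(1/8-C_3)\sigma}$ on a set of size at least $e^{-O(\sigma)}|B|$. On this set $w*\mu_U*f'\geq e^{\sigma/8}$. Hence $(f',\sigma/8)$ is the required witness.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hyper}]
Let $\sigma_0$ be small in terms of $\xi$, and put
\[q=2+2/\sigma_0,\qquad\kappa=1/\theta,\qquad r=\lceil3/\epsilon\rceil,\qquad\eta=8^{-r}\sigma_0/3.\]
We claim that $w_0=|B|\mu_A$ has no $(\kappa,q,\sigma_0)$-witness. Otherwise $r$ applications of Lemma~\ref{lem:smooth} give functions $w_i=w_{i-1}*\mu_{U^i}$, where $w_i$ has an $(O(\kappa),O(1),8^{-i}\sigma_0)$-witness. Let $\ell_i=\log\|w_i\|_\infty$. Since $\|w_i\|_\infty\leq\|w_0*\mu_{U^i}\|_\infty$ and $A$ is spread,
\[\ell_i\leq\eta+\kappa\ell_{i-1}L^{o(1)}/K\leq\eta+L^{-\epsilon/2}\ell_{i-1}.\]
From $\ell_0\leq L$ we get $\ell_r\leq2\eta+L^{-1/2}<8^{-r}\sigma_0$. This contradicts the existence of a witness for $w_r$, and the claim follows.

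Suppose now that $f\leq e^D/|E|$ with $D\geq0$. Put $\psi=w_0*f$ and $\sigma_*=\max(\sigma_0,\theta D)$. By the claim, $|\{\psi\geq e^u\}|\leq e^{-qu}|B|$ for all $u\geq\sigma_*$. As $\sum_x\psi(x)=|B|$,
\[\|\mu_A*f\|_B^2=\frac1{|B|}\sum_x\psi(x)^2\leq e^{\sigma_*}+2\int_{\sigma_*}^\infty e^{(2-q)u}\,du\leq e^{\sigma_*}+\sigma_0\leq e^{2\sigma_0+\theta D}.\]
By homogeneity, if $f'\geq0$ is supported on $E^+$, has mass $t\leq1$, and satisfies $|E|f'\leq\Lambda$ with $\Lambda\geq1$, then
\begin{equation}\label{eq:bounded}
\|\mu_A*f'\|_B\leq e^{\sigma_0}t^{1/2}\Lambda^{\theta/2}.
\end{equation}

For a general $f$ put $\Lambda=\|f\|_E^2/\sigma_0^2$, which is at least $1$ because $\|f\|_E\geq1-o(1)$. Split $f$ into the part where $|E|f\leq\Lambda$ and, for $j\geq1$, the parts where $e^{j-1}\Lambda<|E|f\leq e^j\Lambda$. The $j$-th part has mass at most $\sigma_0^2e^{1-j}$. Summing \eqref{eq:bounded} over the parts and using $\theta=o(1)$, we get
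\[\|\mu_A*f\|_B\leq(1+O(\sigma_0))\Lambda^{\theta/2}\leq(1+O(\sigma_0)+o(1))\|f\|_E^\theta\]
with absolute implied constants. This proves the theorem.
\end{proof}

\section{Counting the solutions}
We first count solutions in spread sets. For even $k$ an $L_2$ estimate is enough. For odd $k$ we combine Theorem~\ref{thm:hyper} with the Kelley--Meka argument, so that the last variable also contributes.

\begin{lemma}\label{lem:count}
Fix $k\geq3$ and $\epsilon\in(0,1)$. Let $j=\lfloor k/2\rfloor$ and $K=L^{2/(k-2)+2\epsilon}$. There is $\eta>0$ such that the following holds for large $L$. Let $B^{j+1}\prec_0\cdots\prec_0B^1$, and let $A_i$ and $A_i'$ be $(K,\eta)$-spread in $B^i$ for $1\leq i\leq j$. If $k$ is odd, let also $A_0\subseteq B^{j+1}$ have density at least $e^{-L}$. Then independent uniform elements of these $k$ sets add up to zero with probability at least $1/(2|B^1|)$.
\end{lemma}
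\begin{proof}
Choose $\xi$ with $(1+\xi)^k\leq1.001$, and take $\eta$ from Theorem~\ref{thm:hyper}. Here $\theta=L^{-2/(k-2)-\epsilon}$. Write $B=B^1$, choose $E\prec_0B^{j+1}$, and put
\[Z=\mu_{A_1}*\cdots*\mu_{A_j},\qquad Z'=\mu_{A_1'}*\cdots*\mu_{A_j'}.\]
Applying Theorem~\ref{thm:hyper} repeatedly, from the narrowest set to the widest, we get
\begin{equation}\label{eq:chain}
\|Z\|_B\leq(1+\xi)^j\exp(\theta^{j-1}L),\qquad\|Z*f\|_B\leq(1+\xi)^j\|f\|_1^{1-\theta^j}\|f\|_E^{\theta^j}
\end{equation}
for all $f\geq0$ supported on $E$. The same holds for $Z'$.

Let $k$ be even. Then $\theta^{j-1}L=o(1)$, so
\[\|Z-\mu_{B^+}\|_B^2=\|Z\|_B^2-|B|/|B^+|\leq0.01,\]
and likewise for $\tilde Z'$. By the Cauchy--Schwarz inequality, $|B|\,Z*Z'(0)\geq0.99-o(1)$, as required.

Now let $k=2j+1$. Put $F=|B|\,Z*\tilde Z$, $\nu=\mu_E*\mu_E$ and $M_i=\sum_x\nu(x)F(x)^i$. Let $s=2\lceil L\rceil$ and $r=100s$. For $y\in G^r$ define
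\[f_y(x)=|B|^{r/2}\mu_E(x)\prod_{i=1}^rZ(y_i-x).\]
Expanding the squares gives
\[\sum_y\|f_y\|_1^2=M_r,\qquad\sum_y\|Z*f_y\|_B^2=M_{r+1},\qquad\sum_y\|f_y\|_E^2=\|Z\|_B^{2r}.\]
By \eqref{eq:chain} and H\"older's inequality,
\[M_r^{1+1/r}\leq M_{r+1}\leq1.001\,M_r^{1-\theta^j}\|Z\|_B^{2r\theta^j}.\]
The last factor is at most $\exp(O(L\theta^j+L^2\theta^{k-2}))=1+o(1)$. Hence $M_r^{1/r}\leq1.001+o(1)$.

We next subtract the main term. For $t=O(1)$, spreadness of $A_1$ and regularity give
\[\mu_{A_1}(B\setminus B_{1-t\lambda})\leq(\mu_{A_1}*\mu_E)(B_{1+\lambda}\setminus B_{1-(t+1)\lambda})=o(1).\]
So $|B|\,Z*\mu_B(x)=Z(x-B)=1-o(1)$ uniformly for $x\in B_{2\lambda}$. The same is true with $Z'$ or $\mu_B$ in place of $Z$. Put $\phi=Z-\mu_B$ and $\phi'=Z'-\mu_B$. Then on $B_{2\lambda}$ we have
\[\Phi:=|B|\,\phi*\tilde\phi=F-1+o(1),\qquad\Psi:=|B|\,\phi*\phi'=|B|\,Z*Z'-1+o(1).\]

The Fourier transforms of $\Phi$ and $\nu$ are non-negative, so all the moments $\sum_x\nu(x)\Phi(x)^i$ are non-negative. Therefore
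\[100^s\sum_x\nu(x)\Phi(x)^s\leq\binom rs\sum_x\nu(x)\Phi(x)^s\leq\sum_x\nu(x)(1+\Phi(x))^r\leq1.01^r.\]
Thus $\sum_x\nu(x)\Phi(x)^s\leq0.03^s$, and the same bound holds for $\Phi'=|B|\,\phi'*\tilde\phi'$. Since $|\widehat\Psi|^2=\widehat\Phi\,\widehat{\Phi'}$, Fourier expansion and the Cauchy--Schwarz inequality give, for every $t\in G$,
\[\sum_x\nu(x)\Psi(x+t)^s\leq\E_{\gamma_1,\dots,\gamma_s}\widehat\nu(\gamma_1\cdots\gamma_s)\prod_{i=1}^s|\widehat\Psi(\gamma_i)|\leq0.03^s.\]

Finally, $\mu_{-A_0}\leq e^L\mu_{B^{j+1}}\leq2e^L\mu_{(B^{j+1})^+}*\nu$. Hence
\[\E_{-A_0}|\Psi|\leq0.03\,(2e^L)^{1/s}\leq0.1,\]
and $|B|\,Z*Z'*\mu_{A_0}(0)\geq0.9-o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
The integer case follows from the cyclic one, by choosing a prime $p$ with $N\sum|a_i|<p\leq2N\sum|a_i|$. So let $A\subseteq G$ have density $\alpha$, and let $L=\log(1/\alpha)+C$ with $C$ large. We may assume that $\epsilon<1$. Take $j$, $K$ and $\eta$ from Lemma~\ref{lem:count}, decreasing $\eta$ if necessary so that it is small. Put $\eta'=\eta/(2k+1)$ and $\alpha(U)=\|1_A*\mu_U\|_\infty$.

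Start with $B=G$, viewed as a Bohr set of rank $1$ and radius $1$. Let $d$ and $\rho$ be the current rank and radius. Suppose that for some $m\geq0$ there is a regular Bohr set $U$, of rank at most $d+m$ and radius at least $\rho\exp(-2\log^4L)$, with
\[\alpha(U)>\alpha(B)e^{\eta'+m/K}.\]
Then we replace $B$ by $U$. Densities do not exceed $1$, so there are at most $L/\eta'$ steps, and the values of $m$ add up to at most $KL$. For the final $B$ we have
\[d\leq KL+1,\qquad\rho\geq\exp(-O(L\log^4L)).\]
By invariance we may translate $A$ so that $|A\cap B|=\alpha(B)|B|$.

Choose $D^{j+1}\prec_0\cdots\prec_0D^1\prec_0B$. Put $a=a_1\cdots a_k$ and $B^l=a\cdot D^l$. For $1\leq i\leq k$ let $l(i)=\lceil i/2\rceil$ and
\[P_i=(a/a_i)\cdot D^{l(i)}\subseteq B_{|a|\lambda}.\]
For each $i$ the sum of $1_A*\mu_{P_i}$ over $B^+$ is at least $|A\cap B|$. Hence some $x$ satisfies
\[\sum_{i=1}^k1_A*\mu_{P_i}(x)\geq(k-o(1))\alpha(B).\]
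Since the process has stopped, each term is at most $\alpha(B)e^{\eta'}$. So each term is at least $\alpha(B)e^{-2k\eta'}$.

It follows that $S_i=a_i\cdot((A-x)\cap P_i)$ has density at least $\alpha(B)e^{-2k\eta'}\geq e^{-L}$ in $B^{l(i)}$. It is $(K,\eta)$-spread there, because every $U$ in the definition of spreadness satisfies
\[\|1_{S_i}*\mu_U\|_\infty\leq\alpha(a_i^{-1}\cdot U)\leq\alpha(B)e^{\eta'+m/K}.\]
By invariance, distinct zero-sum tuples in $S_1\times\cdots\times S_k$ give distinct solutions to \eqref{eq:main} in $A$. By Lemma~\ref{lem:count} and the lower bound for the size of a Bohr set, their number is at least
\[\frac{|S_1|\cdots|S_k|}{2p}\geq\exp(-O(KL^2\log^4L))p^{k-1}\geq\exp(-O(L^{\beta_k+3\epsilon}))p^{k-1}.\]
Replacing $\epsilon$ by $\epsilon/3$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:free}]
At most $k^2N^{k-2}$ solutions have two equal variables. For any $\epsilon'>0$, Theorem~\ref{thm:count} then gives $\log^{\beta_k+\epsilon'}(2/\alpha)\gg\log N$. It remains to note that $1/\beta_k=\frac12-\frac1{2k-2}$.
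\end{proof}

\section{Applications}
A set is a \emph{Sidon set} if its non-zero differences are all distinct. Prendiville~\cite{prend} transferred counting results for dense sets to Sidon sets. Ko\'sciuszko~\cite{kos} used this to obtain the bound below with the exponent $1/7$. Theorem~\ref{thm:count} raises the exponent to $3/8-\epsilon$ already for five variables. We include the short deduction, which follows Prendiville's method.

\begin{theorem}
Fix an invariant equation in $k\geq5$ variables and $\epsilon>0$. If $N\geq3$ and a Sidon set $S\subseteq\{1,\dots,N\}$ contains only constant solutions, then
\[|S|\leq CN^{1/2}\exp\bigl(-(\log\log N)^{\frac12-\frac1{2k-2}-\epsilon}\bigr).\]
\end{theorem}
\begin{proof}
Let $N$ be large and choose $p$ as in the proof of Theorem~\ref{thm:count}. Then $S$ is a Sidon set in $G$, and $|S|=\delta p^{1/2}$ with $\delta\leq2$. For $g=p^{1/2}1_S$ we have $\|\widehat g\|_\infty\leq2p$ and $\sum_\gamma|\widehat g(\gamma)|^4\leq8p^4$.

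Let $t=(\log p)^{-1/5}$ and $B=\mathrm{Bohr}(\{\gamma:|\widehat g(\gamma)|\geq tp\},t)$. The rank of $B$ is at most $8t^{-4}$, so $|B|\geq|S|$. The function $f=g*\mu_B$ satisfies $\|\widehat f-\widehat g\|_\infty\leq2tp$ and $\|f\|_1=\delta p$. The Sidon property gives $\|f\|_2^2\leq p(1+|S|/|B|)\leq2p$. Hence $\{f\geq\delta/2\}$ has density at least $\delta^2/8$.

By telescoping and H\"older's inequality on the Fourier side, the counts of solutions weighted by $f$ and by $g$ differ by $O(tp^{k-1})$. The count for $g$ is $p^{k/2}|S|\leq2p^{k-2}$. For any $\epsilon'>0$, Theorem~\ref{thm:count} therefore gives
\[(\delta/2)^k\exp(-C\log^{\beta_k+\epsilon'}(16/\delta^2))\ll(\log p)^{-1/5},\]
which rearranges to the claim.
\end{proof}

\begin{thebibliography}{99}
\bibitem{behrend} F. A. Behrend, \emph{On sets of integers which contain no three terms in arithmetical progression}, Proc. Nat. Acad. Sci. USA 32 (1946).
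\bibitem{bloom} T. F. Bloom, \emph{Translation invariant equations and the method of Sanders}, Bull. Lond. Math. Soc. 44 (2012).
\bibitem{bs} T. F. Bloom and O. Sisask, \emph{The Kelley--Meka bounds for sets free of three-term arithmetic progressions}, Essent. Number Theory 2 (2023).
\bibitem{bs2} T. F. Bloom and O. Sisask, \emph{An improvement to the Kelley--Meka bounds on three-term arithmetic progressions}, arXiv:2309.02353.
\bibitem{cs} E. Croot and O. Sisask, \emph{A probabilistic technique for finding almost-periods of convolutions}, Geom. Funct. Anal. 20 (2010).
\bibitem{fei} Y. Fei, \emph{Improved almost-periodicity bounds and the Bogolyubov--Ruzsa lemma}, arXiv:2611.38354.
\bibitem{ggmt} W. T. Gowers, B. Green, F. Manners and T. Tao, \emph{On a conjecture of Marton}, Ann. of Math. 201 (2025).
\bibitem{hkl} K. Hosseini, Z. Kelley and S. Lovett, \emph{Improvements and barriers on the Bogolyubov--Ruzsa theorem}, arXiv:2612.03344.
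\bibitem{kelley} Z. Kelley and R. Meka, \emph{Strong bounds for 3-progressions}, FOCS 2023.
\bibitem{kos} T. Ko\'sciuszko, \emph{Counting solutions to invariant equations in dense sets}, arXiv:2306.08567.
\bibitem{ks} T. Ko\'sciuszko and T. Schoen, \emph{New bounds in the Bogolyubov--Ruzsa lemma}, arXiv:2311.04125.
\bibitem{prs} J. Polcyn, C. Reiher and T. Schoen, \emph{The last Schoen theorem}, arXiv:2612.02101.
\bibitem{prend} S. Prendiville, \emph{Solving equations in dense Sidon sets}, Math. Proc. Cambridge Philos. Soc. 173 (2022).
\bibitem{rag} R. Raghavan, \emph{Improved bounds for 3-progressions}, arXiv:2603.27045.
\bibitem{rag2} R. Raghavan, \emph{Improved bounds for the Freiman--Ruzsa theorem}, arXiv:2512.11217.
\bibitem{sanders} T. Sanders, \emph{On the Bogolyubov--Ruzsa lemma}, Anal. PDE 5 (2012).
\bibitem{many} T. Schoen and I. D. Shkredov, \emph{Roth's theorem in many variables}, Israel J. Math. 199 (2014).
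\bibitem{schoen} T. Schoen and O. Sisask, \emph{Roth's theorem for four variables and additive structures in sums of sparse sets}, Forum Math. Sigma 4 (2016).
\bibitem{taovu} T. Tao and V. Vu, \emph{Additive Combinatorics}, Cambridge University Press, 2006.
\end{thebibliography}
\end{document}
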